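\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.85cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linktocpage=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathfrak B}
\newcommand{\pin}{p^{\mathbf{in}}}
\newcommand{\plin}{p^{\mathbf{lin}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}

\title{Nonlinear Landau Damping\\ for Acoustic Waves Propagating in Bubbly Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

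\begin{abstract}
We study the long-time behaviour of the nonlinear effective equations of Caflisch, Miksis, Papanicolaou and Ting for a bounded cloud of gas bubbles in $\R^3$. The bubbles obey the Rayleigh--Plesset equation, with no damping of any kind. We prove that the cloud nevertheless absorbs sound: the pressure decays faster than every power of time, while each bubble converges to a free oscillation. There are two main conclusions.
\begin{enumerate}
\item For a Gevrey distribution of bubble sizes, this holds for weak pulses in every cloud, however large, dense or spatially irregular. The linear dispersive model then approximates the nonlinear pressure uniformly in time. The bubbles keep a positive fraction of the energy forever, and to leading order it is the amount predicted by Foldy's complex refractive index.
\item The bubble oscillations need not be small. Damping persists under perturbation of any damped solution whose final state is non-degenerate. In particular, it holds for plane pulses of arbitrary amplitude in dilute clouds, provided that the radii avoid a discrete set.
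\end{enumerate}
\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Nonlinear Acoustic Waves in Bubbly Media}

Let $\Omega\subset\R^3$ be an open ball of diameter $d$ containing the bubbles, let $I\subset(0,\infty)$ be a compact interval, and let $\TT=\R/2\pi\mathbb Z$. The bubbles at $x\in\Omega$ carry labels $(\mu,\varphi)\in I\times\TT$ and have number density $n(x,\mu)\ge0$. We write
\[
\int f\,dn:=\frac1{2\pi}\int_I\int_\TT f\,n(x,\mu)\,d\varphi\,d\mu .
\]
We take the density and the sound speed of the liquid equal to one. The pressure $p(t,x)$ and the radii $R(t,x,\mu,\varphi)$ then satisfy
\begin{equation}\label{model}
\begin{cases}
\displaystyle \partial_t^2p-\Delta p=\partial_t^2\int \tfrac{4\pi}3R^3\,dn &\text{in }\R\times\R^3,\\[1mm]
R\ddot R+\tfrac32\dot R^2=P(\mu,R)-p(t,x)&\text{for }x\in\Omega,
\end{cases}
\qquad
P:=\Big(p_0+\frac{2\sigma}{R_e}\Big)\Big(\frac{R_e}R\Big)^{3\gamma}-\frac{2\sigma}R-p_0 .
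\end{equation}
Here $p_0>0$ is the ambient pressure, $\sigma\ge0$ the surface tension, $\gamma\ge1$ the polytropic exponent and $R_e$ the equilibrium radius. This is the model of Caflisch, Miksis, Papanicolaou and Ting \cite{CMPT}, written for a population of bubbles as in \cite{CP,Sm}. We consider two populations:
\[
\text{(A)}\quad R_e=\mu,\qquad\qquad\text{(B)}\quad R_e\text{ is a constant.}
\]

Put $z=(R,\dot R)\in(0,\infty)\times\R$. The bubble equation reads
\begin{equation}\label{ode}
\dot z=X(\mu,z)+p\,Z(z),\qquad X:=\Big(\dot R,\ \frac{P-\frac32\dot R^2}R\Big),\qquad Z:=\Big(0,-\frac1R\Big).
\end{equation}
The flow $\Phi^t$ of $X$ preserves the energy
\[
E(\mu,z):=2\pi R^3\dot R^2+U(\mu,R),\qquad U:=-4\pi\int_{R_e}^Rr^2P(\mu,r)\,dr,
\]
and all its orbits are periodic. Let $\omega(\mu,z)$ be the angular frequency of the orbit through $z$, and set $\Psi^\theta z:=\Phi^{\theta/\omega(\mu,z)}z$ for $\theta\in\TT$. At the equilibrium, $\omega$ is the Minnaert frequency. In case (A) it is given by
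\begin{equation}\label{minnaert}
\omega_M(\mu)^2=3\gamma p_0\,\mu^{-2}+2\sigma(3\gamma-1)\mu^{-3}.
\end{equation}
Before the incident wave $\pin$ reaches $\Omega$, we prescribe
\begin{equation}\label{initial}
z(t,x,\mu,\varphi)=\Phi^t\Psi^\varphi(\mu,0),\qquad t\le0 .
\end{equation}
In case (A) the bubbles thus have different sizes and are at rest, and $\varphi$ plays no role. In case (B) they are identical, and they oscillate with different amplitudes and uniformly distributed phases.

By \eqref{ode}, the second time derivative of $\frac{4\pi}3R^3$ is $F-4\pi Rp$, where $F:=4\pi R(P+\frac12\dot R^2)$. We therefore understand the scattering problem for \eqref{model} as \eqref{ode} and \eqref{initial}, coupled to the Lippmann--Schwinger equation
\begin{equation}\label{LS}
p=\pin+\W S,\qquad S:=\int\big(F(\mu,z)-4\pi Rp\big)\,dn,\qquad
\W S(t,x):=\int_\Omega\frac{S(t-|x-y|,y)}{4\pi|x-y|}\,dy .
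\end{equation}
It suffices to solve this problem for $x\in\Omega$. Linearizing it in case (A) gives
\begin{equation}\label{linear}
(\partial_t^2-\Delta)\plin+4\pi\int_I\mu\,n(x,\mu)\Big[\plin-\omega_M\int_0^t\sin\big(\omega_M(t-s)\big)\plin(s)\,ds\Big]d\mu=0 .
\end{equation}
For a single Minnaert frequency, this is the dispersive model which Mukherjee and Sini \cite{MS} derived, on bounded time intervals, from the acoustic transmission problem for many small bubbles. In the frequency domain, \eqref{linear} becomes $(\Delta+\xi^2+q)u=0$ with the Carstensen--Foldy coefficient \cite{CF}
\begin{equation}\label{foldy}
q(\xi,x)=4\pi\xi^2\int_I\frac{\mu\,n(x,\mu)}{\omega_M(\mu)^2-\xi^2}\,d\mu,\qquad\im\xi>0 .
\end{equation}

The system \eqref{model} is conservative and reversible. Yet the boundary values of \eqref{foldy} have a nonzero imaginary part at the resonant frequencies, so the linear theory predicts absorption. Ryutov \cite{Ry} recognized this as an analogue of Landau damping: the bubbles go on oscillating, but they lose their coherence and stop radiating. Smereka \cite{Sm} described the effect by a kinetic equation. He also identified a second mechanism, due to the dependence of the period on the amplitude, which is our case (B).

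We ask whether this picture is correct for the nonlinear equations and for all times. For \eqref{model} with one bubble size, Caflisch \cite{Ca} proved global existence in one space dimension. Well-posedness for related dissipative models is studied in \cite{NR}. We know of no published result on the asymptotic behaviour of \eqref{model}.

\subsection{The Damping of the Pressure}

Let $\B$ be the space of bounded Borel functions on $\Omega$, with the supremum norm $\|\cdot\|$. We set
\[
\jp t:=\max(1,|t|),\qquad w_a(t):=\exp\big(-(\log\jp t)^a\big).
\]
For $a>1$, the function $w_a$ decays faster than every power of $t$.

\begin{assumption}\label{as}
The numbers $\nu>1$, $M_0$ and $t_0$ are fixed and arbitrary. A pair $(n,\pin)$ is called admissible if the following holds.
\begin{enumerate}
\item The function $n\ge0$ is Borel on $\Omega\times\R$, vanishes for $\mu\notin I$, and is smooth in $\mu$, with $|\partial_\mu^kn|\le M_0^{k+1}(k!)^\nu$ for all $k\ge0$.
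\item The function $\pin$ is continuous on $\R\times\overline\Omega$, solves the wave equation in $\R\times\Omega$, and vanishes there for $t\notin[0,t_0]$.
\end{enumerate}
\end{assumption}

No smoothness in $x$ is required of $n$. Plane pulses and pulses emitted by an exterior point source are admissible.

A \emph{state} is a bounded Borel map $b(x,\mu,\varphi)$ with values in a compact subset of $(0,\infty)\times\R$. Let a bar denote the mean over a free orbit, and let $Z$ act on functions as a derivation. The phase-averaged linear response of $S$ at the state $b$ is
\begin{equation}\label{response}
\K^bu(t):=-c^b\,u(t)+\int_0^\infty K^b(r)\,u(t-r)\,dr,\qquad c^b:=4\pi\int\overline R(\mu,b)\,dn,\qquad K^b(r):=\int\overline{Z(F\circ\Phi^r)}(\mu,b)\,dn .
\end{equation}
Its symbol is $q^b(\xi):=-c^b+\int_0^\infty e^{i\xi r}K^b(r)\,dr$. Let $\widehat\W(\xi)$ be the integral operator on $\Omega$ with kernel $e^{i\xi|x-y|}/(4\pi|x-y|)$. A state with bounded $\mu$-derivatives of every order is called \emph{non-degenerate} if
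\begin{itemize}
\item[(N1)] its frequency $v:=\omega(\mu,b)$ satisfies $\inf|\partial_\mu v|>0$;
\item[(N2)] for $\im\xi\ge0$, the equation $u=\widehat\W(\xi)(q^b(\xi)u)$ has only the zero solution in $L^2(\Omega)$.
\end{itemize}
Condition (N1) makes $K^b$ integrable, see Lemma \ref{kernel}. Condition (N2) is the counterpart of the Penrose criterion for plasmas.

We call a solution \emph{damped} if it is global and $\|p(t)\|\le Cw_4(t)$. By Lemma \ref{profile}, a damped solution has a final state $b_\infty:=\lim_{t\to\infty}\Phi^{-t}z(t)$, with bounded $\mu$-derivatives of every order. Our main result is the following.

\begin{theorem}\label{main}
Let the admissible pair $(n_*,\pin_*)$ generate a damped solution with non-degenerate final state. There is $\varepsilon_0>0$ such that the same is true of every admissible pair $(n,\pin)$ with
\[
\sup|n-n_*|+\sup|\pin-\pin_*|\le\varepsilon_0 .
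\]
Moreover, for every $a\ge4$, uniformly over these pairs,
\begin{equation}\label{decay}
\|p(t)\|+\|S(t)\|+\sup_{x,\mu,\varphi}\big|z(t)-\Phi^tb_\infty\big|\le C_a\,w_a(t),\qquad t\ge0 .
\end{equation}
\end{theorem}

By \eqref{LS}, the scattered pressure then decays at the same rates on every bounded subset of $\R^3$. The next two theorems have no hypothesis on a reference solution. We write $\widehat u(\xi):=\int e^{i\xi t}u(t)\,dt$.

\begin{theorem}\label{weak}
In case (A), let $(n,\pin)$ be any admissible pair, and let $\plin$ be the solution of \eqref{linear} with incident wave $\pin$. For all sufficiently small $\varepsilon>0$, the solution with incident wave $\varepsilon\pin$ is global and satisfies \eqref{decay}. For every $\kappa\in(0,1)$ and $a\ge4$,
\begin{equation}\label{approx}
\|p(t)-\varepsilon\plin(t)\|\le C_{a,\kappa}\,\varepsilon^{2-\kappa}\,w_a(t),\qquad t\ge0 .
\end{equation}
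The energy left in the bubbles is
\begin{equation}\label{absorbed}
\lim_{t\to\infty}\int_\Omega\int E(\mu,z(t))\,dn\,dx
=\frac{\varepsilon^2}\pi\int_0^\infty\!\!\int_\Omega\frac{\im q(\xi,x)}\xi\,\big|\widehat{\plin}(\xi,x)\big|^2dx\,d\xi+\mathcal O(\varepsilon^{3-\kappa}),
\end{equation}
with $q$ given by \eqref{foldy}. The coefficient of $\varepsilon^2$ is positive unless $n=0$ almost everywhere or $\pin=0$ in $\R\times\Omega$.
\end{theorem}

\begin{theorem}\label{strong}
\begin{enumerate}
\item In case (A), let $\pin=f(t-x\cdot\mathbf e)$ be an admissible plane pulse, where $|\mathbf e|=1$ and $f\in C_c(\R)$ has any size. There is a discrete set $\Sigma_f\subset(0,\infty)$, independent of $I$, with the following property. If $I\cap\Sigma_f=\emptyset$, then the solution is global and satisfies \eqref{decay} for every admissible $n$ with $\sup n$ sufficiently small.
\item In case (B), there is a discrete set $\Sigma\subset(0,\infty)$ with the following property. If $I\cap\Sigma=\emptyset$ and the initial state $\Psi^\varphi(\mu,0)$ satisfies (N2), then the solution is global and satisfies \eqref{decay} for every sufficiently small admissible $\pin$. For such $I$, condition (N2) holds when $\sup n$ is small.
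\end{enumerate}
\end{theorem}

Theorem \ref{weak} justifies the dispersive model \eqref{linear} as a description of the nonlinear medium on the whole time axis. It needs no bound on the strength of the coupling. It also shows that the absorption predicted by \eqref{foldy} is a permanent transfer of energy to the bubbles.

The obstacle to these results is the \emph{echo}. A pressure acting at time $s$ on incoherent bubbles can make them coherent again at a later time $t$, with an amplification of order $t$, and this can be repeated. For homogeneous plasmas, echoes were controlled by Mouhot and Villani \cite{MV}; see also \cite{BMM,GNR}. There each Fourier mode of the field shifts the harmonics of the distribution by one fixed amount. Here the single number $p(t,x)$ couples all the harmonics of the nonlinear oscillation. A similar coupling occurs for Vlasov equations with trapped orbits, where linear damping is proved in \cite{FHR} and nonlinear results on long finite time intervals are proved in \cite{CL,FRS}. A linear Landau damping of sound by moving particles is studied in \cite{BDFG}.

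To estimate $p(T)$, we proceed in two steps.
\begin{enumerate}
\item \textit{Linearization at a late time.} We linearize around the free evolution of the state reached at the time $T_0=T^{1-6\eta}$, with $\eta$ small. The error is quadratic in $\sup_{[T_0,T]}\|p\|$, and we show that echoes amplify it by at most $\exp(C\log^3T)$. As in the Newton scheme of \cite{MV}, quadratic convergence overcomes this loss.
\item \textit{Scale invariance of the echoes.} An echo preserves the product of time and frequency. The echo operator therefore almost commutes with dilations of time. Since the bubble frequencies are bounded below, a signal emitted near $T_0$ cannot be carried to the time $T$ by any chain of echoes. This is a commuting vector field argument in the spirit of \cite{CL}, based here on the field $s\partial_s-v\partial_v$, where $v$ is the frequency.
\end{enumerate}

Two observations on the scope of the results are in order.
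\begin{enumerate}
\item We take the effective equations \eqref{model} as given. We do not derive them from a fluid with finitely many bubbles.
\item Identical bubbles at rest do not satisfy (N1), and we make no claim about them. For a strong pulse in a dense cloud, we prove only the stability statement of Theorem \ref{main}.
\end{enumerate}

Section \ref{s2} contains the existence theory and the linear estimates. Theorem \ref{main} is proved in Section \ref{s3}, and Theorems \ref{weak} and \ref{strong} in Section \ref{s4}.

\section{Well-posedness and linear stability of the Lippmann--Schwinger equation (\ref{LS})}\label{s2}

Throughout, $C$ and $c$ are positive constants, and estimates are uniform in $x$ and $\varphi$. We often omit $\mu$ from the notation.

\subsection{The Free Oscillation of a Bubble}

\begin{lemma}\label{free}
The maps $\omega$ and $\Psi$ are real analytic in all their variables, including at the equilibrium. There are expansions
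\begin{gather}
F(\Phi^tz)=\sum_{j\ne0}F_j(z)e^{ij\omega t},\qquad R(\Phi^tz)=\sum_lR_l(z)e^{il\omega t},\label{exp1}\\
\big[Z(F\circ\Phi^r)\big](\Phi^sz)=\sum_{j\ne0}\sum_le^{i\omega(jr+ls)}\big(A_{jl}(z)+rB_{jl}(z)\big),\label{exp2}
\end{gather}
where $\omega=\omega(\mu,z)$. Every compact set of points $(\mu,z)$ has a complex neighbourhood on which the coefficients are holomorphic and satisfy
\[
|F_j|+|R_j|\le Ce^{-c|j|},\qquad|A_{jl}|+|B_{jl}|\le Ce^{-c(|j|+|l|)} .
\]
\end{lemma}

\begin{proof}
The function $R\mapsto RP(\mu,R)$ has negative derivative and vanishes at $R_e$. Also $U\to\infty$ as $R\to0$ and as $R\to\infty$. Hence
\[
y_1:=\operatorname{sign}(R-R_e)\sqrt{2U},\qquad y_2:=\sqrt{4\pi R^3}\,\dot R
\]
are global analytic coordinates, depending analytically on $\mu$, and $E=\frac12|y|^2$. The free equation becomes $\dot y_1=gy_2$, $\dot y_2=-gy_1$, where $g(\mu,y_1)=\partial_Ry_1/\sqrt{4\pi R^3}$ is positive and analytic. The period is
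\[
\int_0^{2\pi}\frac{d\theta}{g(\mu,y_1\cos\theta+y_2\sin\theta)},
\]
which is analytic. So is $\Psi$, since it is the flow of $X/\omega$.

The function $F$ is the derivative of $4\pi R^2\dot R$ along $X$, so it has mean zero on every orbit. Since $\Phi^rz=\Psi^{\omega(z)r}z$, the left side of \eqref{exp2} equals
\[
\big[Z(F\circ\Psi^\theta)\big](\Psi^{\theta'}z)+r\,(Z\omega)(\Psi^{\theta'}z)\,\partial_\theta F(\Psi^{\theta+\theta'}z),\qquad\text{at }\theta=\omega r,\ \theta'=\omega s .
\]
The two functions of $(\theta,\theta')$ appearing here are analytic and periodic, with mean zero in $\theta$. All the assertions follow by Fourier expansion.
\end{proof}

Along a solution of \eqref{ode} we have
\begin{equation}\label{energy}
\dot E=-4\pi R^2\dot R\,p,\qquad\text{and hence}\qquad|\dot E|\le C(1+E)|p|,
\end{equation}
because $R^3\le C(1+E)$. Thus $z$ stays in a compact set determined by $\int\|p\|\,dt$.

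\subsection{Existence and Regularity of the Solution}

\begin{lemma}\label{local}
Every admissible pair generates a unique maximal solution. The pressure is continuous in $t$ with values in $\B$ and vanishes for $t\le0$. The solution continues as long as $\|p\|$ stays bounded. If it exists on $[0,T]$, then so do the solutions generated by nearby pairs, and $(p,z)$ is Lipschitz on $[0,T]$ with respect to $(n,\pin)$ in the supremum norms.
\end{lemma}

\begin{proof}
For $t\le0$ and $p=0$ we have $S=0$, since $F$ has mean zero in $\varphi$. In \eqref{ode} and in $S$, replace $p$ by its truncation at the levels $\pm M$. By \eqref{energy}, for $t\le T$ the function $S(t)$ is then Lipschitz with respect to $n$ and $p|_{[0,t]}$. The operator $\W$ has norm at most $\Gamma^{-2}$ for the norm $\sup_te^{-\Gamma t}\|\cdot\|$. For large $\Gamma$, equation \eqref{LS} is therefore solved by contraction, with Lipschitz dependence on the data. The fixed point solves the original problem as long as $\|p\|<M$, and $M$ is arbitrary.
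\end{proof}

We define the \emph{profile} of the solution by $b(t):=\Phi^{-t}z(t)$. It satisfies
\begin{equation}\label{beq}
\dot b=p\,Y(t,\mu,b),\qquad b(0)=\Psi^\varphi(\mu,0),\qquad Y(t,\mu,b):=D\Phi^{-t}(\Phi^tb)\,Z(\Phi^tb).
\end{equation}
Differentiating $\Phi^{-t}=\Psi^{-\omega t}$ shows that
\begin{equation}\label{Y}
Y=Y^0(\mu,b,\omega t)+t\,Y^1(\mu,b,\omega t),\qquad\omega=\omega(\mu,b),
\end{equation}
where $Y^0$ and $Y^1$ are analytic, and periodic in the last variable.

\begin{lemma}\label{profile}
Let $k\ge1$ and $\int_0^T\jp t^{k+1}\|p(t)\|\,dt\le M$. The following holds for $0\le s\le t\le T$, with constants independent of $T$.
\begin{enumerate}
\item We have $|\partial_\mu^ib(t)|\le C$ for $i\le k$, and $|b(t)-b(s)|\le C\int_s^t\jp r\|p(r)\|\,dr$.
\item The map $\mu\mapsto b(t)$ extends holomorphically to $I_t:=\{\mu\in\mathbb C:\operatorname{dist}(\mu,I)<c/\jp t\}$. If $\mu_0\in I$ and $|\mu-\mu_0|<c/\jp t$, then $|b(t,\mu)-b(t,\mu_0)|\le C|\mu-\mu_0|$.
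\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{energy}, $b$ stays in a compact set. By \eqref{Y}, the derivatives of $Y$ of order $i$ in $(\mu,b)$ are $\mathcal O(\jp t^{i+1})$ there. The pressure does not depend on $\mu$. Hence the first assertion follows from \eqref{beq} by Gronwall's lemma and induction on $i$.

For $s\le t$, the map $Y(s,\cdot,\cdot)$ is holomorphic within a distance $c_1/\jp t$ of this compact set, because $\im(\omega s)$ is small there. Its first derivatives there are $\mathcal O(\jp s^2)$. As long as the complex solution of \eqref{beq} stays in that region, Gronwall's lemma gives $|b(s,\mu)-b(s,\mu_0)|\le Ce^{CM}|\mu-\mu_0|$. If $c$ is small compared with $c_1$, it therefore stays there up to time $t$.
\end{proof}

\subsection{Invertibility of the Linearized Equation}

\begin{lemma}\label{kernel}
Suppose that a state $b$ satisfies (N1) and has $k+1$ bounded $\mu$-derivatives. Then $\|K^b(r)\|\le C\jp r^{1-k}$.
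\end{lemma}

\begin{proof}
By \eqref{exp2}, with $v=\omega(\mu,b)$,
\begin{equation}\label{Kb}
K^b(r)=\sum_{j\ne0}\int e^{ijvr}\big(A_{j0}+rB_{j0}\big)(\mu,b)\,dn .
\end{equation}
Integrate by parts $k$ times in $\mu$. There are no boundary terms, since $n$ vanishes to infinite order at the ends of $I$.
\end{proof}

For an operator $\K$ of the form \eqref{response}, with coefficient $c$ and kernel $K$, put $|\K|:=\|c\|+\int_0^\infty\|K(r)\|\,dr$. If $|\K|<\infty$, the contraction argument of Lemma \ref{local} shows that $u-\W\K u=g$ has a unique causal solution, which grows at most exponentially when $g$ is bounded. We call $\K$ \emph{$M$-stable} if
\begin{equation}\label{stable}
\sup_{t\le T}\|u(t)\|\le M\sup_{t\le T}\|(u-\W\K u)(t)\|
\end{equation}
for every $T$ and every continuous $\B$-valued function $u$ vanishing for $t\le0$.

\begin{proposition}\label{wiener}
If $b$ is non-degenerate, then $\K^b$ is $M$-stable for some $M$. If $|\K-\K^b|$ is small enough, then $\K$ is $2M$-stable and its symbol satisfies (N2).
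\end{proposition}

\begin{proof}
We use the Fourier--Laplace transform as in \cite{MS}, followed by an argument of Wiener type in the spirit of \cite{BG}. By Huygens' principle,
\[
\widehat\W(\xi)=\int_0^de^{i\xi t}\,\mathbf 1_\Omega\frac{\sin(t\sqrt{-\Delta})}{\sqrt{-\Delta}}\mathbf 1_\Omega\,dt,
\]
and the integrand vanishes for $t\ge d$. One integration by parts gives $\|\partial_\xi^k\widehat\W\|_{L^2\to L^2}\le C(1+|\xi|)^{-1}$ for $\im\xi\ge0$ and $k\le2$. The explicit kernel gives $\|\partial_\xi^k\widehat\W\|_{L^2\to\B}\le C$. By Lemma \ref{kernel}, $q^b$ and its first two $\xi$-derivatives are bounded in $\B$.

The operator $A(\xi):=\widehat\W(\xi)q^b(\xi)$ is compact on $L^2(\Omega)$, continuous in $\xi$, and tends to zero as $|\xi|\to\infty$. By (N2), the inverse $(1-A)^{-1}$ exists and is uniformly bounded for $\im\xi\ge0$. Write
\[
(1-A)^{-1}=1+A+A^2+H,\qquad H:=A^3(1-A)^{-1}.
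\]
As an operator from $L^2$ to $\B$, $H$ is holomorphic for $\im\xi>0$. Together with its first two derivatives, it is $\mathcal O((1+|\xi|)^{-2})$ in the closed half-plane. Its inverse Fourier transform $\check H(t)$ is thus $\mathcal O(\jp t^{-2})$, and it vanishes for $t<0$ by a shift of contour. Comparing Laplace transforms, the solution of $u-\W\K^bu=g$ is
\[
u=g+\W\K^bg+(\W\K^b)^2g+\check H*g .
\]
This proves \eqref{stable}. The last assertion follows by absorption, since $|\K-\K^b|$ bounds both the operator norm of $\K-\K^b$ and the difference of the symbols.
\end{proof}

\section{Proof of Theorem \ref{main}: Stability of the Damping}\label{s3}

The main step is the following estimate, which involves no smallness assumption.

\begin{proposition}\label{key}
Fix $M\ge1$, $a\ge4$ and $0<\eta\le\frac1{100}$. There are constants $C$ and $T_*$ with the following property. Let $T\ge T_*$ and $T_0:=T^{1-6\eta}$. Suppose that an admissible pair generates a solution on $[0,T]$ such that
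\begin{itemize}
\item[(H1)] $\|p(t)\|\le M\jp t^{-7}$ on $[0,T]$;
\item[(H2)] the state $b_0:=b(T_0)$ satisfies $|\partial_\mu[\omega(\mu,b_0)]|\ge1/M$;
\item[(H3)] $\K^{b_0}$ is $M$-stable.
\end{itemize}
Then, with $\delta:=\sup_{T_0\le t\le T}\|p(t)\|$,
\begin{equation}\label{keyest}
\|p(T)\|\le w_a(T)+e^{C(\log T)^3}\delta^2,\qquad\|S(T)\|\le w_a(T)+T^C\delta .
\end{equation}
\end{proposition}

We prove it in the next three subsections, taking $T$ large throughout. Put
\[
\ell:=\log T,\qquad N:=\lceil\ell^a\rceil,\qquad\Theta:=T^\eta,
\]
and introduce the scales
\[
L:=\Theta T_0,\qquad\tau:=\Theta^2T_0,\qquad\tau_1:=\Theta^3T_0,\qquad\Lambda:=\Theta^4T_0,\qquad\text{so that }T=\Theta^2\Lambda .
\]
The letter $\lambda$ denotes a quantity of the form $\ell^C$, which may change from line to line. We never take more than $N$ derivatives. Consequently, any fixed power of $k!$ with $k\le N$ is bounded by $\lambda^k$.

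A quantity is called \emph{negligible} if it is $\mathcal O(\exp(-c\ell^{a+1}))$. Both $\Theta^{-N/2}$ and $e^{-c\Theta}$ are negligible. A negligible quantity remains so after multiplication by $e^{C\ell^3}$, and it is eventually smaller than $w_a(T)$.

\subsection{Linearization around the Free Evolution of $b_0$}

Let $v_0:=\omega(\mu,b_0)$. We first take the frequency as the variable of integration.

\begin{lemma}\label{density}
Let $h$ be holomorphic in $\mu\in I_{T_0}$, with $|h|\le1$. There is a function $G(x,v)$, smooth in $v$ and supported in $1/C\le v\le C$, such that
\[
\int h\,\phi(v_0)\,dn=\int G(v)\phi(v)\,dv\quad\text{for all continuous }\phi,\qquad|\partial_v^kG|\le C(\lambda T_0)^k\quad\text{for }k\le N .
\]
In particular, $\int G(v)e^{i\xi v}dv$ is negligible for real $|\xi|\ge L$.
\end{lemma}

\begin{proof}
Fix $\varphi$; we average over it at the end. By (H2), $G=nh/|v_0'|$, expressed as a function of $v=v_0(\mu)$. By Lemma \ref{profile} and Cauchy's estimates, $v_0'=\mathcal O(1)$ and $v_0''=\mathcal O(T_0)$ in a complex neighbourhood of $I$ of width $c/T_0$. After reducing $c$, the function $1/v_0'$ is holomorphic and bounded there. Hence the $k$-th $\mu$-derivatives of $h$, $1/v_0'$ and $n$ are bounded by $C(\lambda T_0)^k$ for $k\le N$.

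Now $\partial_v=(1/v_0')\partial_\mu$. Expanding $\partial_v^kG$ gives at most $(k+3)^k$ products of $k+3$ factors, each product carrying $k$ derivatives in total. This proves the bound on $\partial_v^kG$. After $N$ integrations by parts, the last integral is at most $C(\lambda/\Theta)^N$.
\end{proof}

Apply the lemma to $F_j$, $4\pi R_l$, $A_{jl}$ and $B_{jl}$, evaluated at $(\mu,b_0(\mu))$. Call the resulting densities $f_j$, $\rho_l$, $\alpha_{jl}$ and $\beta_{jl}$. By Lemmas \ref{free} and \ref{profile}, they satisfy the bounds of Lemma \ref{density} with the additional factors $e^{-c|j|}$, $e^{-c|l|}$ and $e^{-c(|j|+|l|)}$, respectively. Put
\[
G_{jl}(r,v):=\alpha_{jl}(v)+r\beta_{jl}(v),\qquad\psi_{jl}:=v\big(j(t-s)+ls\big)=v\big(jt+(l-j)s\big).
\]

Let $T_0\le t\le T$. By \eqref{beq} and \eqref{Y},
\[
b(t)-b_0=\int_{T_0}^tp(s)Y(s,\mu,b_0)\,ds+\mathcal O(T^C\delta^2)=\mathcal O(T^C\delta).
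\]
The first two derivatives of $\Phi^t$ are $\mathcal O(T^2)$ on compact sets. The chain rule gives
\[
D(F\circ\Phi^t)(b_0)\,Y(s,\mu,b_0)=\big[Z(F\circ\Phi^{t-s})\big](\Phi^sb_0).
\]
Insert $z(t)=\Phi^tb(t)$ in the definition of $S$. Taylor's formula and \eqref{exp1}--\eqref{exp2} yield
\begin{equation}\label{expansion}
\begin{split}
S(t)={}&\sum_{j\ne0}\int f_je^{ijvt}dv-p(t)\sum_l\int\rho_le^{ilvt}dv\\
&+\sum_{j\ne0}\sum_l\int_{T_0}^t\!\int e^{i\psi_{jl}}G_{jl}(t-s,v)\,p(s)\,dv\,ds+\mathcal O(T^C\delta^2).
\end{split}
\end{equation}
The first sum is negligible for $t\ge L$. Taking $t=T$ proves the second estimate in \eqref{keyest}.

We shall also use that
\begin{equation}\label{early}
\sum_{j\ne0}\sum_l\Big|\int e^{i\psi_{jl}}G_{jl}(t-s,v)\,dv\Big|\quad\text{is negligible if }\ \tfrac12\tau_1\le t\le T\ \text{ and }\ 0\le s\le\frac{4t}\Theta .
\end{equation}
Indeed, if $|l-j|\le\Theta/8$, then $|jt+(l-j)s|\ge t/2\ge L$ and Lemma \ref{density} applies. The remaining terms sum to $\mathcal O(Te^{-c\Theta})$.

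Fix a Gevrey function $\zeta$ with $0\le\zeta\le1$, $\zeta=0$ on $(-\infty,\frac14]$ and $\zeta=1$ on $[\frac12,\infty)$. For $u$ vanishing on $(-\infty,\tau]$, define the \emph{echo operator}
\begin{equation}\label{echo}
\E u(t):=\sum_{j\ne0}\sum_{l\ne0}\int_0^t\!\int\zeta\Big(|j|\frac{t-s}s\Big)\,e^{i\psi_{jl}}\,G_{jl}(t-s,v)\,u(s)\,dv\,ds .
\end{equation}
Let $\K_L$ be $\K^{b_0}$ with its kernel restricted to $0\le r\le L$. Finally, set $u:=\chi p$, where $\chi$ is continuous, $0\le\chi\le1$, $\chi=0$ for $t\le\tau$ and $\chi=1$ for $t\ge\tau+1$.

Consider \eqref{expansion} for $\tau_1/2\le t\le T$.
\begin{itemize}
\item The first sum, and the terms of the second sum with $l\ne0$, are negligible.
\item In the third sum, the contribution of $(1-\chi)p$ is negligible by \eqref{early}.
\item By \eqref{Kb}, the remaining terms with $l=0$ add up to $\K^{b_0}u$. By Lemma \ref{density}, this differs negligibly from $\K_Lu$.
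\item If $l\ne0$, $s\ge\tau$ and the cutoff in \eqref{echo} is not equal to one, then $|j|(t-s)\le s/2$. Hence $|j(t-s)+ls|\ge\tau/2\ge L$. So the remaining terms with $l\ne0$ differ negligibly from $\E u$.
\end{itemize}
For $t\ge\tau_1$ we have $u=p=\W S$. For $t\le\tau_1+1$, the functions $u$, $\K_Lu$ and $\E u$ are $\mathcal O(T^C)$. We conclude that
\begin{equation}\label{lineq}
u-\W\K_Lu-\W\E u=g+\widetilde g\qquad\text{on }(-\infty,T],
\end{equation}
where $g$ and $\widetilde g$ are continuous and vanish for $t\le\tau$, and
\begin{equation}\label{sources}
g=0\ \text{ for }t\ge\tau_1+1,\qquad\|g\|\le T^C,\qquad\|\widetilde g\|\le T^C\delta^2+\text{negligible}.
\end{equation}

\subsection{Estimates for the Echo Operator}

By (H1), (H2) and Lemmas \ref{profile} and \ref{kernel}, we have $|\K_L|\le C$ and $|\K_L-\K^{b_0}|\le C/L$. Hence $\K_L$ is $2M$-stable. The causal inverse $\T:=(1-\W\K_L)^{-1}$ satisfies
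\begin{equation}\label{CT}
\|\T h(t)\|\le C\sup_{s\le t}e^{-c(t-s)/L}\|h(s)\| .
\end{equation}
This is the argument of Combes and Thomas \cite{CT}. The delays in $\W\K_L$ are at most $L+d$. Conjugation by $e^{ct/L}$ therefore changes this operator by $\mathcal O(c)$ in norm. For small $c$, the change is absorbed in \eqref{stable}.

Let $\Gamma:=C_1\ell^2$, where $C_1$ is a large constant. For $k\in\{0,N\}$, let $\mathcal X_k$ be the Banach space of $C^k$ functions from $(-\infty,T]$ to $\B$ that vanish for $t\le\tau$, with the norm
\[
\|h\|_k:=\max_{0\le i\le k}\ \sup_{\tau\le t\le T}\Big(\frac t\tau\Big)^{-\Gamma}\Big(\frac t\Lambda\Big)^i\|\partial_t^ih(t)\| .
\]
The operators $\T$ and $\W$ commute with $\partial_t$. For $\tau\le s\le t$, each weight at time $t$ is at most $e^{N(t-s)/\tau}\le e^{c(t-s)/L}$ times its value at time $s$. By \eqref{CT}, $\T$ and $\W$ are thus bounded on $\mathcal X_0$ and $\mathcal X_N$, uniformly in $T$. Note also that $(T/\tau)^\Gamma\le e^{C\ell^3}$.

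\begin{lemma}\label{echolemma}
If $C_1$ is large enough, the following holds.
\begin{enumerate}
\item We have $\|\E h\|_k\le T^{-1}\|h\|_k$ for $k=0$ and $k=N$.
\item If $h\in\mathcal X_0$ is supported in $[\tau,2\tau_1]$ and $\sup\|h\|\le1$, then $\|\E h\|_N\le T^C$, and $\E h$ is negligible on $[T/4,T]$.
\item If $\|h\|_N\le1$, then $\E h$ is negligible on $[T/4,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Part 1.} For $y$ near $1$, substitute $(s,v)\mapsto(ys,v/y)$ in the integral defining $\E h(yt)$. The phase, the cutoff and the measure are unchanged, so
\[
\E h(yt)=\sum_{j,l\ne0}\int_0^t\!\int\zeta\Big(|j|\frac{t-s}s\Big)e^{i\psi_{jl}}\,G_{jl}\big(y(t-s),v/y\big)\,h(ys)\,dv\,ds .
\]
Differentiate $i\le k$ times at $y=1$. The left side becomes $t^i\partial_t^i\E h(t)$. On the right, $m$ derivatives of the factor $G_{jl}$ are bounded by $CTe^{-c(|j|+|l|)}L^m$. Likewise, $m$ derivatives of $h(ys)$ are bounded by $(s/\tau)^\Gamma\Lambda^m\|h\|_k$. On the support of the cutoff, $t/s\ge1+1/(4|j|)$. Leibniz' rule gives
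\[
t^i\|\partial_t^i\E h(t)\|\le CT^2\,(\Lambda+L)^i\Big(\frac t\tau\Big)^\Gamma\|h\|_k\sum_{j\ne0}e^{-c|j|}\Big(1+\frac1{4|j|}\Big)^{-\Gamma}.
\]
We have $(\Lambda+L)^i\le2\Lambda^i$ for $i\le N$. Since $\frac c2|j|+\frac\Gamma{5|j|}\ge c'\sqrt\Gamma$, the last sum is at most $C\exp(-c'\sqrt{C_1}\,\ell)$. It remains to take $C_1$ large.

\textit{Part 2.} This time we substitute only $v\mapsto v/y$:
\[
\E h(yt)=\frac1y\sum_{j,l\ne0}\int_\tau^{2\tau_1}\!\!\int\zeta\Big(|j|\frac{yt-s}s\Big)e^{iv(jt+(l-j)s/y)}\,G_{jl}\big(yt-s,v/y\big)\,h(s)\,dv\,ds .
\]
No $y$-derivative falls on $h$. Take $m\le N$ derivatives of each factor at $y=1$. For the cutoff they are bounded by $(\lambda|j|)^m$, because $|j|t/s\le|j|+\frac12$ on the support of $\zeta'$. For the exponential they are bounded by $(\lambda(1+|l-j|)\tau_1)^m$. For $G_{jl}$ they are bounded by $CTe^{-c(|j|+|l|)}(\lambda T_0)^m$. Using $\sum_je^{-c|j|}|j|^i\le C^{i+1}i!$, we obtain
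\[
t^i\|\partial_t^i\E h(t)\|\le T^C(\lambda\tau_1)^i\le T^C\Lambda^i,\qquad i\le N .
\]
This is the first assertion. The second follows from \eqref{early}, since $2\tau_1\le T/\Theta$ and the cutoff does not depend on $v$.

\textit{Part 3.} Fix $t\in[T/4,T]$. The vector field $D:=s\partial_s-v\partial_v$ is divergence free in the $(s,v)$-plane, and
\[
D\psi_{jl}=-jvt .
\]
Let $V_{jl}:=\zeta\,G_{jl}\,h$ be the amplitude in \eqref{echo}. It is of class $C^N$ and has compact support in $\{0<s<t,\ v>0\}$. We integrate by parts $N$ times along $D$. Since $(D\circ v^{-1})^N=v^{-N}(D+N)\cdots(D+1)$,
\[
\Big|\iint e^{i\psi_{jl}}V_{jl}\,dv\,ds\Big|\le\iint\frac{|(D+N)\cdots(D+1)V_{jl}|}{(|j|vt)^N}\,dv\,ds .
\]
For $m\le N$ we have
\[
|D^m\zeta|\le(\lambda|j|)^m,\qquad|D^mG_{jl}|\le CTe^{-c(|j|+|l|)}(\lambda T_0)^m,\qquad\|D^mh\|\le e^{C\ell^3}(\lambda\Lambda)^m .
\]
Moreover $v\ge1/C$ on the support of $V_{jl}$. Summing over $j$ and $l$ gives
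\[
\|\E h(t)\|\le e^{C\ell^3}(\lambda\Lambda/T)^N\le e^{C\ell^3}\Theta^{-N},
\]
which is negligible.
\end{proof}

\subsection{End of the Proof of Proposition \ref{key}}

By Part 1 of Lemma \ref{echolemma}, the operator $1-\T\W\E$ is invertible on $\mathcal X_0$ and on $\mathcal X_N$, with inverse of norm at most $2$. Equation \eqref{lineq} reads
\[
u=\T\W\E u+\T g+\T\widetilde g .
\]
By \eqref{sources} and \eqref{CT}, $\T g$ is $\mathcal O(T^C)$, and it is negligible for $t\ge\frac32\tau_1$. Multiplying by a continuous cutoff, we find $u_1\in\mathcal X_0$, supported in $[\tau,2\tau_1]$, such that $\sup\|u_1\|\le T^C$ and $\T g-u_1$ is negligible.

By Part 2 of the lemma, $\|\T\W\E u_1\|_N\le T^C$. Hence the equation
\begin{equation}\label{u2}
u_2=\T\W\E(u_1+u_2)
\end{equation}
has a solution with $\|u_2\|_N\le T^C$. By Parts 2 and 3, $\E(u_1+u_2)$ is negligible on $[T/4,T]$. On $[\tau,T/4]$ it is bounded by $e^{C\ell^3}$. Since $e^{-cT/L}$ is negligible, \eqref{u2} and \eqref{CT} show that $u_2(T)$ is negligible.

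The remainder $u_3:=u-u_1-u_2$ satisfies
\[
u_3=\T\W\E u_3+(\T g-u_1)+\T\widetilde g .
\]
Inverting in $\mathcal X_0$ and using \eqref{sources}, we get
\[
\|u_3(T)\|\le(T/\tau)^\Gamma\|u_3\|_0\le e^{C\ell^3}\delta^2+\text{negligible}.
\]
Finally, $p(T)=u(T)=u_2(T)+u_3(T)$. This proves the first estimate in \eqref{keyest}. \qed

\subsection{End of the Proof of Theorem \ref{main}}

Let $p_*$ and $b_*$ be the pressure and the profile of the reference solution, with $\|p_*(t)\|\le C_*w_4(t)$. Let $b_{*,\infty}$ be its final state and $\K_*$ the response of that state. Suppose that the solution generated by $(n,\pin)$ satisfies
\begin{equation}\label{boot}
\|p(t)\|\le(C_*+2)\,w_4(t)\qquad\text{on }[0,T'] .
\end{equation}

\medskip\noindent\textit{Verification of (H1)--(H3).}
By \eqref{boot}, condition (H1) holds. By Lemma \ref{profile}, $b(t)$ is bounded in $C^k(I)$ for each $k$. These bounds do not depend on $T'$ or $\varepsilon_0$. For $t_1\le t\le T'$, Lemmas \ref{local} and \ref{profile} give
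\[
|b(t)-b_{*,\infty}|\le C\int_{t_1}^\infty\jp sw_4(s)\,ds+C(t_1)\,\varepsilon_0 .
\]
Given $\varepsilon_1>0$, we can thus choose $t_1$, and then $\varepsilon_0\le\varepsilon_1$, so that the right side is at most $\varepsilon_1$.

By interpolation, $\omega(\mu,b(t))$ is then within $C\varepsilon_1^{1/2}$ of $\omega(\mu,b_{*,\infty})$ in $C^1(I)$. For small $\varepsilon_1$, its $\mu$-derivative is therefore bounded away from zero. By \eqref{Kb} and Lemma \ref{kernel}, the kernels of $\K^{b(t)}$ and $\K_*$ differ by at most $C\min(\varepsilon_1\jp r^2,\jp r^{-2})$. Hence $|\K^{b(t)}-\K_*|\le C\varepsilon_1^{1/4}$.

We fix $\varepsilon_1$ so small that Proposition \ref{wiener} applies. Then (H1)--(H3) hold whenever $t_1\le T_0\le T\le T'$, with a constant $M$ independent of $T'$ and of any further reduction of $\varepsilon_0$.

\medskip\noindent\textit{Global existence.}
Apply Proposition \ref{key} with $a=5$ and $\eta=\frac1{100}$. For large $T\le T'$, with $\ell=\log T$,
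\[
\|p(T)\|\le e^{-\ell^5}+(C_*+2)^2\exp\big(C\ell^3-2(0.94)^4\ell^4\big).
\]
Since $2(0.94)^4>1$, the right side is at most $w_4(T)$ for $T\ge t_2$, where $t_2$ is independent of $T'$ and $\varepsilon_0$. By Lemma \ref{local}, we can reduce $\varepsilon_0$ so that the solution exists on $[0,t_2]$ and satisfies $\|p-p_*\|\le w_4(t_2)$ there. Thus \eqref{boot} holds on $[0,t_2]$, and on any interval where it holds, it holds with $C_*+1$ in place of $C_*+2$.

By continuity, the solution is global and \eqref{boot} holds for all times. The bounds of the previous paragraph pass to the limit $t\to\infty$, so $b_\infty$ is non-degenerate.

\medskip\noindent\textit{The rate of decay.}
Fix $a>4$, and choose $\eta\le\frac1{100}$ with $2(1-6\eta)^a\ge\frac32$. Take $t_3$ large and set $\kappa_0:=\frac12(\log t_3)^{4-a}$. By \eqref{boot},
\[
\|p(t)\|<\exp\big(-\kappa_0(\log t)^a\big)\qquad\text{on }[t_3^{1-6\eta},t_3].
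\]
Suppose that equality is reached at a first time $T>t_3$. Then \eqref{keyest} gives
\[
e^{-\kappa_0\ell^a}\le e^{-\ell^a}+\exp\big(C\ell^3-\tfrac32\kappa_0\ell^a\big).
\]
This is impossible for large $t_3$, because $\kappa_0\le\frac12$ and $\kappa_0\ell^a\ge\frac12\ell^4$. So the strict inequality holds for all $t\ge t_3$. As $a$ is arbitrary, $\|p(t)\|\le C_aw_a(t)$ for every $a$.

The bound on $S$ now follows from the second estimate in \eqref{keyest}. Finally, Lemma \ref{profile} gives
\[
|z(t)-\Phi^tb_\infty|\le C\jp t\,|b(t)-b_\infty|\le C\jp t\int_t^\infty\jp s\|p(s)\|\,ds .
\]
This completes the proof of \eqref{decay}. \qed

\section{Proofs of Theorems \ref{weak} and \ref{strong}}\label{s4}

We use two classical facts. The first is Rellich's lemma \cite{CK}: an outgoing solution of the Helmholtz equation with real nonzero frequency and zero far field vanishes outside a ball. The second is unique continuation \cite{FG,JK}: if $u\in H^2_{\rm loc}$ satisfies $|\Delta u|\le C|u|$ in a connected open set and vanishes on a subset of positive measure, then $u=0$.

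\subsection{Weak Pulses in an Arbitrary Cloud}

We are in case (A). Let $e:=(\mu,0)$ be the state of rest. The linearization of \eqref{ode} at $e$ is
\begin{equation}\label{linode}
\mu(\ddot r+\omega_M^2r)=-p,\qquad r=R-\mu,
\end{equation}
and that of $F$ is $-4\pi\mu^2\omega_M^2r$. Hence
\[
c^e=4\pi\int_I\mu n\,d\mu,\qquad K^e(t)=4\pi\int_I\mu n\,\omega_M\sin(\omega_Mt)\,d\mu .
\]
So $q^e$ is the function $q$ of \eqref{foldy}, and $\plin=\pin+\W\K^e\plin$.

\begin{lemma}\label{rest}
The state $e$ is non-degenerate for every admissible $n$.
\end{lemma}

\begin{proof}
Condition (N1) follows from \eqref{minnaert}. For $\im\xi>0$,
\[
\im(\bar\xi q)=4\pi|\xi|^2\,\im\xi\int_I\frac{\omega_M^2+|\xi|^2}{|\omega_M^2-\xi^2|^2}\,\mu n\,d\mu\ge0 .
\]
By continuity, $\im(\bar\xi q)\ge0$ also for real $\xi$. Let $u=\widehat\W(\xi)(qu)$, and extend $u$ to $\R^3$ by this formula. Then $(\Delta+\xi^2+q)u=0$, with $q=0$ outside $\Omega$.

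If $\im\xi>0$, we test this equation with $\overline{\xi u}$ and take the imaginary part:
\[
\im\xi\int_{\R^3}\big(|\nabla u|^2+|\xi|^2|u|^2\big)+\int_\Omega\im(\bar\xi q)|u|^2=0 .
\]
Hence $u=0$. If $\xi$ is real and nonzero, Green's formula gives $\xi^2\int_{\mathbb S^2}|u^\infty|^2+\int_\Omega\im(\xi q)|u|^2=0$, where $u^\infty$ is the far field. Thus $u^\infty=0$, and $u=0$ by Rellich's lemma and unique continuation. Finally, $q(0,\cdot)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Apply Theorem \ref{main} with the reference pair $(n,0)$. It gives global existence and \eqref{decay}, uniformly for $0<\varepsilon\le\varepsilon_*$, for some $\varepsilon_*>0$.

\medskip\noindent\textit{Comparison with the linear model.}
Let $z^{\rm lin}[p]=(r,\dot r)$ be the causal solution of \eqref{linode}, and let $m(t):=\sup_{s\le t}\|p(s)\|$. The trajectories lie in a fixed compact set, on which $E$ is comparable to $|z-e|^2$. So \eqref{energy} gives $|z(t)-e|\le C\int_0^t\|p\|\le C\jp tm(t)$. The free flow of \eqref{linode} is bounded. By Duhamel's formula,
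\[
|z-e-z^{\rm lin}[p]|\le C\jp t^3m(t)^2,\qquad\text{and hence}\qquad\|S-\K^ep\|\le C\jp t^3m(t)^2 .
\]
We have $(1-\W\K^e)(p-\varepsilon\plin)=\W(S-\K^ep)$. Proposition \ref{wiener} shows that $\plin$ is bounded and that
\[
\|p(t)-\varepsilon\plin(t)\|\le C\jp t^3m(t)^2,\qquad m(t)\le C\varepsilon+C\jp t^3m(t)^2 .
\]
By continuity, $m(t)\le C\varepsilon$ as long as $\varepsilon\jp t^3\le c$. When $\varepsilon\jp t^3>c$, estimate \eqref{decay} gives $\|p(t)\|\le C\jp t^{-3}\le C\varepsilon$. In both cases,
\begin{equation}\label{poly}
\|p(t)-\varepsilon\plin(t)\|\le C\varepsilon^2\jp t^3 .
\end{equation}

For a given $t$, take $\varepsilon=\varepsilon_*w_a(t)^{1/2}$ in \eqref{poly} and \eqref{decay}. This gives $\|\plin(t)\|\le C\jp t^3w_a(t)^{1/2}$. So $\plin$ is $\mathcal O(w_a)$ for every $a$, and the left side of \eqref{poly} is also bounded by $C_aw_a(t)$. A weighted geometric mean of these two bounds gives \eqref{approx}, since $a$ is arbitrary.

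\medskip\noindent\textit{The absorbed energy.}
We now know that $\|p(t)\|\le C\varepsilon w_a(t)$ and $|z-e|\le C\varepsilon$. By \eqref{approx} and Duhamel's formula, $|z-e-\varepsilon z^{\rm lin}[\plin]|\le C\varepsilon^{2-\kappa}\jp t$. Write $(r,\dot r)=z^{\rm lin}[\plin]$. Then \eqref{energy} yields
\[
E(\mu,b_\infty)=-\varepsilon^2\int_0^\infty4\pi\mu^2\,\dot r\,\plin\,dt+\mathcal O(\varepsilon^{3-\kappa})
=2\pi\mu\,\varepsilon^2\,\big|\widehat{\plin}(\omega_M(\mu),x)\big|^2+\mathcal O(\varepsilon^{3-\kappa}).
\]
The second equality is the energy identity for \eqref{linode}. The boundary values of \eqref{foldy} satisfy
\[
\im q(\xi,x)=\frac{2\pi^2\xi\,\mu\,n(x,\mu)}{|\omega_M'(\mu)|}\qquad\text{at }\xi=\omega_M(\mu),
\]
and $\im q=0$ at the other positive frequencies. Integrating against $n$ and changing variables gives \eqref{absorbed}.

Suppose finally that the coefficient of $\varepsilon^2$ vanishes and that $n$ is not zero almost everywhere. For $\xi$ in a set of positive measure, the function $u:=\widehat{\plin}(\xi,\cdot)$ then vanishes on a subset of $\Omega$ of positive measure. It solves $(\Delta+\xi^2+q)u=0$ in $\Omega$, so $u=0$ in $\Omega$. Hence $\widehat{\pin}(\xi,\cdot)=u-\widehat\W(qu)=0$ for these $\xi$. Since $\widehat{\pin}$ is entire in $\xi$, we conclude that $\pin=0$ in $\R\times\Omega$.
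\end{proof}

\subsection{Strong Pulses and Identical Bubbles}

\begin{proof}[Proof of Theorem \ref{strong}]
\textit{Part 1.} Take the reference pair $(0,\pin)$. Then $p=\pin$, so the reference solution is damped. Condition (N2) holds because $q^b=0$. The bubbles at different points feel time translates of the same pulse. Their final frequency is therefore a function $v_f(\mu)$ alone. By Lemma \ref{free}, it is positive and analytic on $(0,\infty)$.

We claim that $v_f$ is not constant. In the variables $R/\mu$ and $t/\mu$, the bubble has equilibrium radius one and surface tension $\sigma/\mu$, and the forcing has $L^1$ norm $\|f\|_{L^1}/\mu$. As $\mu\to\infty$, the rescaled final state thus tends to rest, by \eqref{energy}. Hence $\mu v_f(\mu)\to\sqrt{3\gamma p_0}$, which proves the claim.

The set $\Sigma_f$ of critical points of $v_f$ is therefore discrete. If $I$ avoids it, then (N1) holds and Theorem \ref{main} applies.

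\medskip\noindent\textit{Part 2.} The pair $(n,0)$ generates the solution $p=0$, with the constant profile $\Psi^\varphi(\mu,0)$. Its frequency $v(\mu)=\omega(\mu,(\mu,0))$ is positive and analytic on $(0,\infty)$. For large $\mu$, the energy of this orbit is at most $C\mu^3$, so $|\dot R|\le C$ while $\mu/2\le R\le\mu$. The period is thus at least $c\mu$, and $v$ is not constant.

Let $\Sigma$ be the discrete set of critical points of $v$. If $I\cap\Sigma=\emptyset$, then (N1) holds, and under (N2) Theorem \ref{main} applies to the reference pair $(n,0)$. Applied to the reference pair $(0,0)$, the same theorem shows that (N2) holds when $\sup n$ is small.
\end{proof}

\end{document}
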